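\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The sharp exponent for congruence classes of triangles in $\F_q^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

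\begin{abstract}
Let $Q$ be a non-degenerate quadratic form on $\F_q^d$, where $q$ is any odd prime power and $d$ is even. We prove that every set of at least $q^{\frac{d+1}{2}+\epsilon}$ points determines a positive proportion of all congruence classes of triangles. The exponent $\frac{d+1}{2}$ is best possible for every field and every form. It improves the exponents $\frac{2d+1}{3}$ and, in the plane, $\frac85$ of Bennett, Hart, Iosevich, Pakianathan and Rudnev, and the exponent $\frac d2+\frac35$ of Pham, Shen and Xue. We also obtain the sharp exponent $2-\frac1k$ for planar configurations of $k+1$ points, and the sharp exponent $\frac12$ for the set of ratios $\frac{c-a}{b-a}$. The main step is a description, valid in every positive characteristic, of the incidences that occur in excess of the Szemer\'edi--Trotter bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

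Problems of Erd\H os--Falconer type ask how many points of $\F_q^d$ are needed to force a positive proportion of all configurations of a given kind. For pairs of points this is the distance problem studied by Iosevich and Rudnev (\cite{IR}). Here we determine the critical exponent for triples.

\begin{definition}
Let $Q$ be a non-degenerate quadratic form on $\F_q^d$. Two $(k+1)$-tuples of points are \emph{congruent} if an element of $\F_q^d\rtimes O(Q)$ carries one to the other. For $E\subset\F_q^d$, let $T^d_{k,Q}(E)$ be the set of congruence classes that meet $E^{k+1}$.
\end{definition}

For $k\le d$ the total number of classes has order $q^{\binom{k+1}2}$. Following work in \cite{CEHIK} and \cite{BIP}, Bennett, Hart, Iosevich, Pakianathan and Rudnev (\cite{BHIPR}) proved that a positive proportion of them occur once $|E|\ge Cq^{d-\frac{d-1}{k+1}}$. For triangles this exponent is $\frac{2d+1}3$. In the plane they lowered it to $\frac85$ and showed that it cannot be smaller than $\frac32$. Pham, Shen and Xue then obtained $\frac d2+\frac35$ for triangles in even dimensions (\cite{PSX1}), and the optimal exponent $\frac{d+1}2$ in odd dimensions (\cite{PSX2}).

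Recently Lewko (\cite{Lew}) and Miao and Xie (\cite{MX}) proved the Szemer\'edi--Trotter theorem over prime fields, and Pham, Shen, Tran and Xue (\cite{PSTX}) built on this to settle the distance problem in even dimensions over prime fields, up to logarithms. These incidence bounds depend on the characteristic $p$. For $q=p^n$ the corresponding bounds with $q$ in place of $p$ are false, because of vector spaces over subfields. Murphy and Petridis (\cite{MP}) showed that such spaces also affect distance problems. We show that they do not change the critical exponent for triangles.

\subsection{Statement of main results}

\begin{theorem}\label{main}
Let $d\ge2$ be even and $\epsilon>0$. There is $c=c(d,\epsilon)>0$ such that for every odd prime power $q$, every non-degenerate quadratic form $Q$ on $\F_q^d$ and every $E\subset\F_q^d$,
$$\text{if }\ |E|\ge q^{\frac{d+1}2+\epsilon},\ \text{ then }\ |T^d_{2,Q}(E)|\ge cq^3 .$$
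\end{theorem}

We deduce this from a planar theorem, which holds for any number of points. In the plane the number of classes of $(k+1)$-tuples has order $q^{2k-1}$.

\begin{theorem}\label{plane}
Let $k\ge2$ and $\epsilon>0$. There is $c=c(k,\epsilon)>0$ such that for every prime power $q$, every non-degenerate quadratic form $Q$ on $\F_q^2$ and every $E\subset\F_q^2$,
$$\text{if }\ |E|\ge q^{2-\frac1k+\epsilon},\ \text{ then }\ |T^2_{k,Q}(E)|\ge cq^{2k-1}.$$
\end{theorem}

Pham (\cite{Pham}) had obtained the exponent $2-\frac2{2k+1}$ for $x_1^2+x_2^2$ in the anisotropic case. The form $x_1x_2$ yields the following sum-product estimate.

\begin{corollary}\label{ratio}
For $\epsilon>0$ there is $c(\epsilon)>0$ such that for every prime power $q$ and every $A\subset\F_q$ with $|A|\ge q^{\frac12+\epsilon}$,
$$\left|\left\{\frac{c-a}{b-a}:\ a,b,c\in A,\ a\ne b\right\}\right|\ge c(\epsilon)q .$$
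\end{corollary}

Over prime fields the exponent $\frac35$ was obtained in \cite{MPRRS}, and $\frac12+\epsilon$ follows from \cite{Lew}. A subfield of order $\sqrt q$ shows that $\frac12$ is optimal.

\begin{remark}
The approach of \cite{BHIPR} is to compare $\sum_g|E\cap gE|^3$, summed over rigid motions, with $|E|^6/q^3$. This alone cannot give Theorem \ref{plane}. Let $Q=x_1x_2$, $q=r^2$ and $E=A\times\F_q$, where $A$ is a union of $K$ additive cosets of $\F_r$. The sum is then $\gg K^2r^5q^4$, which is too large until $|E|$ is about $q^{13/8}$. So some triangles must be discarded, and we have to identify them.
\end{remark}

\subsection{Sharpness of results}

\begin{theorem}\label{sharp}
Let $0<\eta<1$, let $q$ be large in terms of $\eta$, and let $Q$ be non-degenerate.

i) For $k\ge 2$ there is $E\subset\F_q^2$ with $|E|\ge\frac\eta2q^{2-\frac1k}$ and $|T^2_{k,Q}(E)|\le(2\eta)^kq^{2k-1}$.

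ii) For $d$ even and $q$ odd there is $E\subset\F_q^d$ with $|E|\ge\frac\eta2q^{\frac{d+1}2}$ and $|T^d_{2,Q}(E)|\le4\eta^2q^3+O(q^2)$.
\end{theorem}

These are variants of the Cartesian examples in \cite{BHIPR}. Together with Theorem \ref{main} and \cite{PSX2}, they show that the critical exponent for triangles is $\frac{d+1}2$ in every dimension $d\ge2$. We do not reach the endpoint $|E|\ge Cq^{\frac{d+1}2}$ for even $d$, and our constants are not explicit.

\section{Proof of the main result}

We argue by contradiction in an ultraproduct, using Hrushovski's coarse dimension (\cite{Hr}; see also \cite{BB}). Fix a non-principal ultrapower ${}^*\mathbb N$. Elements of $\overline{\F}_p$, finite sets, lists and polynomials are coded by integers. A sequence of such objects thus defines an \emph{internal} object, coded in ${}^*\mathbb N$, to which the usual algebra and counting apply. A number is \emph{finite} if it is bounded by an ordinary integer, and $O(\cdot)$, $\ll$, $\asymp$ refer to finite factors.

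Let $q=p^n$ be infinite, and let $\K$ be the ultraproduct of the fields $\overline{\F}_p$. Write $\lg N$ for the standard part of $\log N/\log q$. Polynomials may have infinite degree, but algebraic dependence and transcendence degree always refer to polynomials of finite degree.

For a countable $\cA\subset{}^*\mathbb N$, let $\dcl(\cA)$ be the set of objects definable in arithmetic from $\cA$ and finitely many fixed parameters, which include $q$. It is closed under taking the first object with a definable property. In particular $\K_\cA=\K\cap\dcl(\cA)$ is an algebraically closed field. Put
$$\delta(c/\cA)=\inf\{\lg|Y|:\ c\in Y,\ Y\in\dcl(\cA)\},\qquad \delta(c)=\delta(c/\emptyset).$$
We use the following standard facts, whose proofs are recalled in the appendix.
\begin{itemize}
\item[(D1)] $\delta(c,c'/\cA)=\delta(c/\cA)+\delta(c'/\cA,c)$. Hence adding a parameter $c$ with $\delta(c)=0$ changes no value of $\delta$.
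\item[(D2)] If $\cA\subset\cA'$, there is $c'$ with the same type as $c$ over $\cA$ and $\delta(c'/\cA')=\delta(c/\cA)$.
\item[(D3)] Every non-empty internal set $Y$ contains some $c$ with $\delta(c/\cA)\ge\lg|Y|$.
\end{itemize}

For a power $s$ of $p$ and a tuple $c$ in $\K$, let $\tr_s(c/\cA)$ be the transcendence degree over $\K_\cA$ of the tuples $c^{s^i}$, $i\in\mathbb Z$, where powers are taken coordinatewise.

\begin{lemma}\label{count}
Let $s\in\dcl(\cA)$ be an infinite power of $p$. If $c\in\K$ and $\tr_s(c/\cA)\le m$, then $c$ lies in an $\cA$-definable set of size $O(s^m)$. For every tuple $c$ we have $\delta(c/\cA)\le\tr_s(c/\cA)\lg s$.
\end{lemma}

\begin{proof}
There is a non-zero $G$ of finite degree over $\K_\cA$ with $G(c,c^s,\dots,c^{s^m})=0$. As $s$ is infinite, $G(X,X^s,\dots,X^{s^m})\neq0$. For tuples, treat one coordinate at a time and use (D1).
\end{proof}

\begin{lemma}\label{disjoint}
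If subsets $Y_i\subset Y$ have size at least $L$ and pairwise intersections of size at most $L^2/(2|Y|)$, then $\Sigma=\sum_i|Y_i|\le2|Y|$.
\end{lemma}

\begin{proof}
There are at most $\Sigma/L$ sets, so Cauchy--Schwarz gives $\Sigma^2/|Y|\le\Sigma+\Sigma^2/(2|Y|)$.
\end{proof}

We identify the line $y=ax+b$ with the pair $(a,b)$. The next proposition is proved in Section \ref{secstr}. Its hypothesis says that the Szemer\'edi--Trotter bound fails by a power of $q$.

\begin{proposition}\label{str}
Let $Z\subset\F_{q^2}^2$ and the integer $t$ be definable, with $2\le t\le|Z|^{1/2}$. Let $\ell$ be a non-vertical line with $t\le|\ell\cap Z|\le2t$, and let $P_0,P_1\in\ell\cap Z$ satisfy
\begin{equation}\label{fail}
\delta(\ell)+2\delta(P_i/\ell)+\lg t>2\lg|Z|\qquad(i=0,1).
\end{equation}
Put $\cB=\dcl(\ell)\cap\dcl(P_0)\cap\dcl(P_1)$. Then there are a power $s\in\cB$ of $p$ and finite integers $e,f,m\ge1$ such that $s^m\asymp q^2$ and
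\begin{itemize}
\item[(a)] $\tr_s(P_0/\ell)=e$, $\ \tr_s(\ell/P_0)=f$, $\ \tr_s(P_0/\cB)\le2e+f-1$;
\item[(b)] $t\ll|Z|/s^{e+f-1}$;
\item[(c)] $\delta(P_0/\cB)\ge\delta(P_0/\ell)+(e+f-1)\lg s$;
\item[(d)] $(P_0^{s^i})_{i\in\mathbb Z}$ and $(P_1^{s^i})_{i\in\mathbb Z}$ satisfy the same equations of finite degree over $\K_\ell$.
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{plane}}

Suppose that $|T^2_{k,Q}(E)|/q^{2k-1}\to0$ along a sequence of sets satisfying the hypothesis. Pass to the ultraproduct, with $q,Q,E$ as fixed parameters. Put
$$N=|E|,\qquad\nu=\lg N,\qquad\kappa=k\nu-(2k-1)>0 .$$
Let $G^+$ be the group of direct motions, which has index two in the full group.

\medskip\noindent\emph{Motions as lines.}
If $Q$ is anisotropic, identify it with the norm form of $\F_{q^2}$. Then $G^+$ consists of the maps $v\mapsto av+b$ with $a^{q+1}=1$, and as in \cite{PQSTX} we put $P(v,v')=(v,v')$ and $\ell_g=(a,b)$. Otherwise $Q(v)=v^{(1)}v^{(2)}$ in suitable coordinates, and $gv=(av^{(1)}+b_1,\,a^{-1}v^{(2)}+b_2)$ with $a\in\F_q^*$. Take the first $\zeta\in\F_{q^2}\setminus\F_q$ and put
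$$P(v,v')=\bigl(v^{(1)}+\zeta v'^{(2)},\ v'^{(1)}+\zeta v^{(2)}\bigr),\qquad \ell_g=(a,\ b_1-\zeta ab_2).$$
In both cases $gv=v'$ if and only if $P(v,v')\in\ell_g$, the slope satisfies $a^q=a^{\pm1}$, and $(v,v')$ and $(P,P^q)$ are related by an invertible linear map. Let $Z=P(E\times E)$. Then $|Z|=N^2$ and $|\ell_g\cap Z|\le N$.

\medskip\noindent\emph{Reduction to a dichotomy.}
Let $\Omega$ be the set of $(g,v_0,\dots,v_k)\in G^+\times E^{k+1}$ with all $gv_i\in E$. We claim that each element of $\Omega$ satisfies one of the following:
\begin{itemize}
\item[(I)] it lies in a definable set of size $O(N^{2k+2}/q^{2k-1})$;
\item[(II)] $\delta(v_0,\dots,v_k)<(k+1)\nu$.
\end{itemize}
There are only countably many definable sets, so by saturation finitely many of them then witness (I) or (II) for all of $\Omega$. Discard from $E^{k+1}$ the finitely many sets arising in (II). At least $N^{k+1}/2$ tuples remain, and by (I) only $O(N^{2k+2}/q^{2k-1})$ pairs of them lie in a common $G^+$-orbit. By Cauchy--Schwarz they meet $\gg q^{2k-1}$ orbits, a contradiction.

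To prove the claim, fix an element of $\Omega$. Put $\ell=\ell_g$, $P_i=P(v_i,gv_i)$ and $\alpha_i=\delta(P_i/\ell)$, and relabel so that $\alpha_0\ge\dots\ge\alpha_k$. Let $t$ be the largest power of $2$ not exceeding $|\ell\cap Z|$. Then $\delta(t)=0$ and $\alpha_0\le\lg t\le\nu$. Assume that (I) fails. Then
\begin{equation}\label{big}
\delta(\ell)+\alpha_0+\dots+\alpha_k\ge(2k+2)\nu-(2k-1)=(k+2)\nu+\kappa .
\end{equation}
Since $\delta(\ell)\le3$, the number $t$ is infinite. Also $\delta(\ell)+\alpha_0+\alpha_1+\alpha_2>4\nu$, which implies \eqref{fail}. Apply Proposition \ref{str}, with $t$ added to the fixed parameters, and put $\sigma=\lg s=2/m$.

Let $f'=f$ if $m$ is even and $f'=f/2$ if $m$ is odd. The slope $a$ of $\ell$ lies in a set $\Theta(P_0,t)$ of size $O(s^{f'})$, where $\Theta$ is a definable function. For even $m$ this follows from (a) and Lemma \ref{count}. For odd $m$, the number $s'=q/s^{(m-1)/2}$ satisfies $s'^2\asymp s$, and $a^q=a^{\pm1}$ gives $\tr_{s'}(a/P_0,t)\le f$, so we apply the lemma with $s'$.

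Put $L=(2k-1)m/2$, so that $s^L\asymp q^{2k-1}$. By (a) we can write $\alpha_0=e\sigma-\varrho$ with $\varrho\ge0$. By (D1), $\delta(\ell)+\alpha_0\le2\nu+f'\sigma$. Thus \eqref{big} gives
\begin{equation}\label{upper}
(ke+f')\sigma-k\varrho\ge k\nu+\kappa=L\sigma+2\kappa,\qquad\text{and so}\qquad ke+f'>L .
\end{equation}
Now consider the conditions $a\in\Theta(P_0,t)$, $|\Theta(P_0,t)|\ll q^{\sigma f'}$ and $t\ll N^2q^{-\sigma(e+f-1)}$, with the implied constants fixed. They define a subset of $\Omega$, which contains our element by (b). Its size is
$$\ll\sum_tN^2s^{f'}t^k\ll N^{2k+2}s^{f'-k(e+f-1)},$$
the sum being over powers of $2$. Since (I) fails,
\begin{equation}\label{lower}
k(e+f-1)-f'<L .
\end{equation}

Suppose that $m$ is odd. Then \eqref{upper} and \eqref{lower} give $k(f-1)<f$, so $f=1$ and $|L-ke|<\frac12$. This is impossible, as $2L$ is odd. Hence $m$ is even and $L$ is an integer. The same inequalities now give $(k-2)(f-1)=0$ and $L=ke+f-1$. With $\mu=2e+f-1$ this says $L=k\mu/2$, and we obtain
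\begin{equation}\label{crit}
\nu=\frac{\mu\sigma}2+\frac\kappa k,\qquad k\varrho+2\kappa\le\sigma .
\end{equation}

\medskip\noindent\emph{The remaining tuples satisfy} (II).
By (c), $\delta(P_0/\cB)\ge\mu\sigma-\varrho>(\mu-1)\sigma$, so $\tr_s(P_0/\cB)=\mu$. As $q\asymp s^{m/2}$, also $\tr_s(v_0,gv_0/\cB)=\mu$. Let $h=\tr_s(v_0/\cB)$. Lemma \ref{count} gives $\delta(gv_0/\cB,v_0)\le(\mu-h)\sigma$, and therefore
\begin{equation}\label{dense}
\nu\ge\delta(v_0/\cB)\ge h\sigma-\varrho .
\end{equation}
By \eqref{crit} this forces $2h<\mu+1$, that is, $h\le\mu/2$. Likewise $\tr_s(gv_0/\cB)\le\mu/2$. The two numbers have sum at least $\mu$, so $h=\mu/2$.

Embed $E$ in $\K^m$ by $v\mapsto(v,v^s,\dots,v^{s^{m/2-1}})$. By Lemma \ref{count} and (D3), a variety $W'$ of finite degree satisfies $\lg|W'\cap E|\le\sigma\dim W'$. Let $W$ be the locus of $v_0$ over $\K_\cB$. It is irreducible of dimension $h$, it contains $v_1$ by (d), and $\lg|W\cap E|\ge h\sigma-\varrho$ by \eqref{dense}.

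For a small rational $\eta>0$, consider all irreducible varieties $W'$ with the dimension and degree of $W$ that contain at least $q^{\lambda}$ points of $E$, where $\lambda$ is a rational number in $(h\sigma-\varrho-\eta,\,h\sigma-\varrho)$. Two of them meet in dimension at most $h-1$, and \eqref{crit} gives
$$(h-1)\sigma<2(h\sigma-\varrho-\eta)-\nu .$$
By Lemma \ref{disjoint}, $\sum|W'\cap E|\le2N$. The union of the sets $(W'\cap E)^2$ contains $(v_0,v_1)$ and is definable from $s$, and $\delta(s)=0$. Hence $\delta(v_0,v_1)\le\nu+h\sigma<2\nu$, which gives (II). \qed

\subsection{Proof of Theorem \ref{main}}

In this subsection $q$ is an ordinary odd prime power. We use the isotropic quotients of Pham, Shen and Xue (\cite{PSX1}, \cite{PSX2}) and three standard facts, all proved in \cite[Section 2]{PSX2}. At most $|E|^2/q+q^{d/2}|E|$ pairs $(v,w)\in E^2$ satisfy $Q(v-w)=0$. For $d\ge3$ there are at least $q^{d-2}$ isotropic one-dimensional subspaces. Finally, a triangle with non-singular Gram matrix is determined up to congruence by that matrix, and the other triangles form $O(q^2)$ classes.

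We may assume that $\epsilon\le\frac12$ and that $q$ is large. If $d\ge4$, shrink $E$ if necessary so that $|E|\le q^{d-1}$. By averaging, there is an isotropic one-dimensional subspace $U$ such that at most $3|E|$ pairs satisfy $v-w\in U$. So the image of $E$ in $\F_q^d/U$ has at least $|E|/3$ points, and some coset of $U^\perp/U$ contains at least $|E|/(3q)$ of them. The space $U^\perp/U$ is non-degenerate of dimension $d-2$, and passing to it preserves Gram matrices.

Iterating, we reach a planar set of size at least $3^{-d}q^{\frac32+\epsilon}\ge q^{\frac32+\frac\epsilon2}$, all of whose Gram matrices occur in $E$. By Theorem \ref{plane} it has $\gg q^3$ Gram matrices. \qed

\section{Proof of Proposition \ref{str}}\label{secstr}

We first find a polynomial relation between Frobenius powers of the line and Frobenius powers of the point. We then replace it by a relation of finite degree. Finally we show that the powers occurring in it are, up to finite factors, powers of a single number $s$.

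Throughout, $\ell=(a,b)$, and $P=(x,y)$ stands for either of $P_0,P_1$. Put $\alpha=\delta(P/\ell)$ and $\beta=\delta(\ell/P)$. Every condition involving $P$, $\alpha$ or $\beta$ is imposed for both points. Adding $\cB$ to the parameters does not change $\alpha$ or $\beta$. Capital letters $X,Y,A,B$ denote variables.

\subsection{The auxiliary polynomial}

Let $\cA\subset\cB$, and let $Z'\subset Z$ and the integer $t'$ be $\cA$-definable, with $2\le t'\le|Z'|^{1/2}$ and $|\ell\cap Z'|\ge t'$. Put
$$M=\lfloor4|Z'|/t'^2\rfloor+1\asymp|Z'|/t'^2,\qquad D=t'M\asymp|Z'|/t' .$$
Call $(\cA,Z',t')$ \emph{admissible} if
\begin{equation}\label{adm}
\lg M<\beta,\qquad\lg D<\alpha+\beta,\qquad\delta(\ell/\cA)-\lg D>\max(\lg M,\ \lg D-\alpha).
\end{equation}
The triple $(\emptyset,Z,t)$ is admissible. This follows from \eqref{fail}, from $\alpha\le\lg t$, and from $\beta\ge\delta(\ell)+\alpha-\lg|Z|$.

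The interpolation in the next proof is of the kind introduced by Lewko (\cite{Lew}). The factors that we keep are analogues of the flexy surfaces of Ellenberg and Hablicsek (\cite{EH}).

\begin{lemma}\label{aux}
For an admissible triple, $\cB$ contains a power $r\le D$ of $p$ and a non-zero polynomial $\Phi$ such that $\lg r>\max(\lg M,\lg D-\alpha)$ and
$$\Phi(a,b,x^r,y^r)=0 .$$
Its degree is less than $M$ in the first two variables and at most $D/r$ in the last two.
\end{lemma}

\begin{proof}
Consider polynomials $F(X,Y,A)$ of degree less than $D$ in $(X,Y)$ and less than $M$ in $A$. Require that $u^M$ divide $F(x'+u,y'+Au,A)$ for all $(x',y')\in Z'$. These are at most $2M^2|Z'|<MD^2/2$ linear conditions, so there is a non-zero $\cA$-definable solution. Call a line $(a',b')$ \emph{rich} if it contains at least $t'$ points of $Z'$. Every rich line \emph{lies on} $F$, in the sense that $F(X,a'X+b',a')=0$.

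Let $F_1$ be an irreducible factor of $F$, of degrees $D_1$ in $(X,Y)$ and $M_1$ in $A$. Write it in the coordinates $X$, $A$, $B=Y-AX$.

If $X$ does not occur, then $F_1$ defines a curve of degree $M_1$ in the $(A,B)$-plane. Either this curve is the pencil through a point of $Z'$, or each point of $Z'$ lies on at most $M_1$ of its lines. In both cases at most $M_1D$ rich lines lie on $F_1$.

Otherwise $F_1=G(X^{r_1},A,B)$, where $r_1$ is a power of $p$ and the first partial derivative $G'$ is non-zero. Then $G'(X^{r_1},A,B)$ is coprime to $F_1$. It is the coefficient of $u^{r_1}$ in $F_1(X+u,Y+Au,A)$, so in the original coordinates its degrees in $Y$ and $A$ are at most $D_1$ and $M_1+r_1$. Each line on $F_1$ gives a common zero $(Y,A)$ of these two polynomials over the field of rational functions in $X$. By B\'ezout's theorem there are at most $D_1(2M_1+r_1)$ such lines.

Choose a rational $\rho$ strictly between the two sides of the last inequality in \eqref{adm}, and let $r$ be the least power of $p$ with $r\ge q^\rho$. The factors of the first kind and those with $r_1<r$ carry at most $D(3M+q^\rho)$ rich lines. These form an $\cA$-definable set that is too small to contain $\ell$. So $\ell$ lies on the product $F^*$ of the factors with $r_1\ge r$, and in particular $r\le D$.

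Using $B^r=Y^r-A^rX^r$, write
$$F^*=\sum_{i}\sum_{j<r}A^iB^j\,\Phi_{ij}(X^r,Y^r).$$
If $l$ is the largest value of $i+j$ that occurs, the coefficient of $A^l$ in the original coordinates is $\sum_j(-X)^j\Phi_{l-j,j}(X^r,Y^r)\ne0$. Hence $l<M$. Terms with different $j$ have different degrees in $(X,Y)$ modulo $r$, so $\deg\Phi_{ij}\le D/r$. This defines $\Phi$.
\end{proof}

In particular $\alpha,\beta>0$, so $x\neq0$ and $a\ne0$.

\subsection{Smooth relations}

For $i\in{}^*\mathbb Z$ write $x_i=x^{p^i}$, and similarly for $y,a,b$. A \emph{frame} consists of two disjoint sets $I,J\subset{}^*\mathbb Z$ of finite cardinality and numbers $H_i\gg1$ for $i\in S=I\cup J$, all in $\cB$, such that
\begin{itemize}
\item $H_ip^i/p^{i'}$ is infinitesimal whenever $i<i'$ in $S$;
\item $\lg(H_ip^{i-\min I})<\alpha$ for $i\in I$, and $\lg(H_jp^{j-\min J})<\beta$ for $j\in J$.
\end{itemize}
We call the elements of $S$ \emph{digits}. Consider the affine space with coordinates $(X_i,Y_i)_{i\in I}$, $(A_j,B_j)_{j\in J}$, and its point $z=((x_i,y_i)_{i\in I},(a_j,b_j)_{j\in J})$. Two affine subspaces pass through $z$:
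\begin{align*}
\Lambda_P&=\{X_i=x_i,\ Y_i=y_i,\ B_j=y_j-x_jA_j\},\quad\text{with coordinates }(A_j)_{j\in J},\\
\Lambda_\ell&=\{A_j=a_j,\ B_j=b_j,\ Y_i=a_iX_i+b_i\},\quad\text{with coordinates }(X_i)_{i\in I}.
\end{align*}
Let $\deg_i$ be the degree in the variables with index $i$. For a rational function in lowest terms we take the larger of the degrees of numerator and denominator. A function has \emph{degree $O(H)$} if $\deg_i=O(H_i)$ for all $i$.

\begin{lemma}\label{kron}
Let $R$ be a rational function of degree $O(H)$ on $\Lambda_P$, definable from $P$ and parameters $\cA$ with $\delta(\ell/\cA,P)=\beta$. If $R$ is regular at $z$ and $R(z)=0$, then $R=0$. The same holds with $P,\beta$ and $\ell,\alpha$ interchanged.
\end{lemma}

\begin{proof}
Substitute $A_j=A^{p^{j-\min J}}$ in the numerator. Distinct monomials remain distinct. If $R\ne0$, we get a non-zero polynomial that has $a_{\min J}$ as a root and whose degree has $\lg$ less than $\beta$. This contradicts $\delta(\ell/\cA,P)=\beta$.
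\end{proof}

A \emph{relation} is a non-zero polynomial $\Psi\in\cB$ of degree $O(H)$, in some frame, with $\Psi(z)=0$. By Lemma \ref{kron} it vanishes on $\Lambda_P$ and $\Lambda_\ell$. It is \emph{smooth} if none of its first partial derivatives vanishes at $z$. Below, higher derivatives $\partial^{(l)}$ are Hasse derivatives.

\begin{lemma}\label{smooth}
Given a relation, there is a smooth relation in a frame obtained by deleting some digits and replacing each remaining pair $(i,H_i)$ by $(i+l_i,H_ip^{-l_i})$, where $1\le p^{l_i}\ll H_i$.
\end{lemma}

\begin{proof}
Run the following procedure. For each variable $V$, find the least $l$ with $\partial_V^{(l)}\Psi(z)\ne0$.
\begin{itemize}
\item If there is none, all coefficients of $\Psi$ as a polynomial in $V$ vanish at $z$. Replace $\Psi$ by the first non-zero one, delete $V$, and restart.
\item If $p\mid l$, write $\Psi=\sum_{h<p}V^h\Psi_h$, with each $\Psi_h$ a polynomial in $V^p$ and the other variables. All $\Psi_h$ vanish at $z$. Replace $\Psi$ by the first non-zero one, take $V^p$ as a variable in place of $V$, and restart.
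\item Otherwise $\Psi^V=\partial_V^{(l-1)}\Psi$ vanishes at $z$ and $\partial_V\Psi^V$ does not.
\end{itemize}
After $O(\log q)$ steps the third case holds for every variable. Testing finitely many linear combinations of the $\Psi^V$, we find one with all partial derivatives non-zero at $z$.

We check that the output lies in $\cB$. The procedure uses $z$ only to ask for the first member of a list of polynomials of degree $O(H)$ that does not vanish at $z$. Run it also with ``at $z$'' replaced by ``on $\Lambda_{P_0}$'', by ``on $\Lambda_{P_1}$'' and by ``on $\Lambda_\ell$''. Suppose that the runs first differ at step $h$. Then $\delta(h)=0$, and the list at that step is definable from $h$ and any one of $P_0,P_1,\ell$. By Lemma \ref{kron}, its first member not vanishing on $\Lambda_P$, or on $\Lambda_\ell$, is also its first member not vanishing at $z$. So the runs agree, and the output is definable from each of $P_0,P_1,\ell$.

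The output therefore vanishes on $\Lambda_\ell$. Move $(X_i,Y_i)$ from $z$ by $(u,a_iu)$ and look at the lowest power of $u$. It can cancel only if $X_i$ and $Y_i$ were both deleted or both raised to the same power. The same holds for $A_j$ and $B_j$, using $\Lambda_P$.
\end{proof}

Given a smooth relation, define the missing coordinates as rational functions:
\begin{equation}\label{missing}
A_i=-\frac{\Psi_{X_i}}{\Psi_{Y_i}},\quad B_i=Y_i-A_iX_i\quad(i\in I),\qquad
X_j=\frac{\Psi_{A_j}}{\Psi_{B_j}},\quad Y_j=B_j+A_jX_j\quad(j\in J).
\end{equation}
Put $\mathbf P=(X_i,Y_i)_{i\in S}$ and $\mathbf L=(A_i,B_i)_{i\in S}$. Differentiating $\Psi$ along the two subspaces shows that $\mathbf P$ has the constant value $(x_i,y_i)_{i\in S}$ on $\Lambda_P$, and $\mathbf L$ has the constant value $(a_i,b_i)_{i\in S}$ on $\Lambda_\ell$. Call $\Psi$ \emph{tame} if one of the following holds:
\begin{itemize}
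\item[(T1)] every $H_i/p$ is infinitesimal;
\item[(T2)] $\deg_i\Psi\cdot\deg_j(A_i|_{\Lambda_P})=O(H_j)$ and $\deg_j\Psi\cdot\deg_i(X_j|_{\Lambda_\ell})=O(H_i)$ for all $i\in I$, $j\in J$.
\end{itemize}
A smooth relation of finite degree satisfies (T2) with all $H_i=1$.

\begin{lemma}\label{tame}
Given an admissible triple and an infinite $\omega\in\cB$ with $\lg\omega=0$, there is a tame relation whose digits satisfy $1\le p^i\le\omega D$.
\end{lemma}

\begin{proof}
Take $\Phi$ and $r$ from Lemma \ref{aux}, and a rational $\eta\in(0,1)$ with
$$\lg M+5\eta<\min(\beta,\lg r),\qquad \lg(D/r)+5\eta<\alpha .$$
Let $h=1$ if $n$ is finite, and $h=\lfloor\eta^2n/100\rfloor$ otherwise. Then $\lg p^h>0$, so integers below $q^5$ have at most $c$ places in base $p^h$, with $c$ finite. Choose an infinite integer $\omega_1\in\cB$ such that $K=5\omega_1^{4c}\le\sqrt\omega$.

Consider the polynomials of degree less than $KM$ in each of the first two variables and less than $K\lfloor D/r\rfloor$ in each of the last two. The multiples of $\Phi$ have codimension at most a fraction $4/K$ of the dimension of this space. At least a fraction $\omega_1^{-4c}$ of its monomials have exponents all of whose places in base $p^h$ are at most $p^h/\omega_1$. Hence some non-zero multiple of $\Phi$ involves only such monomials.

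Introduce separate variables for each place. This gives a relation with $H_i\le p^h/\omega_1$ for all $i$, with $H_jp^j\le KM$ on $J$, and with $r\le p^i$ and $H_ip^i\le KD$ on $I$. Apply Lemma \ref{smooth} to get a smooth relation $\Psi$. If $n$ is finite, it satisfies (T1).

Let $n$ be infinite. All digits lie in $[0,5n]$, so at most $5/\eta$ of the gaps between consecutive digits exceed $\eta n$. Thus there is an integer $g\in[\eta n,2\eta n]$ in $\cB$ such that no gap lies in $(g,g+10h]$. Split $S$ into \emph{clusters} at the gaps larger than $g$. Each cluster lies in $I$ or in $J$. For a cluster with least digit $i$ and greatest digit $i+L_i$, replace each variable with index $i'$ in the cluster by the $p^{i'-i}$-th power of the corresponding variable with index $i$. The least digits, with $H_i=p^{L_i+g+2h}$, form a frame. In it, $\Psi$ becomes a smooth relation $\widetilde\Psi$ with $\deg_i\widetilde\Psi=O(p^{L_i+h})$, since the partial derivatives in the retained variables commute with the substitution.

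For each old digit $i'\in I$, make the same substitution in $A_{i'}$ and restrict to the new $\Lambda_P$. This gives a function $\psi_{i'}$ with $\deg_j\psi_{i'}=O(p^{L_j+h})$ and value $a_{i'}$ at $z$. If $i'<i''$ are consecutive in a cluster, then $\psi_{i'}^{\,p^{i''-i'}}-\psi_{i''}$ has degree $O(H)$ and vanishes at $z$. By Lemma \ref{kron} it is zero. Hence $\psi_i^{\,p^{L_i}}=\psi_{i+L_i}$, and so
$$\deg_j\psi_i=O(p^{L_j+h-L_i}).$$
This is the first half of (T2) for $\widetilde\Psi$. The second half is symmetric.
\end{proof}

\subsection{Relations of finite degree}

Let $\Psi$ be tame. Define \emph{moves} $\tau_i(u)$, $i\in S$, each changing only two coordinates:
$$(X_i,Y_i)\mapsto(X_i+u,\,Y_i+uA_i)\quad(i\in I),\qquad(A_j,B_j)\mapsto(A_j+u,\,B_j-uX_j)\quad(j\in J).$$
Let $m_{ij}$ and $m'_{ij}$ be the coefficients of $u$ in $A_i(\tau_j(u)z)$ and $X_j(\tau_i(u)z)$. The \emph{graph} of $\Psi$ joins $i\in I$ to $j\in J$ when $m_{ij}\ne0$. Put $c_i=\Psi_{Y_i}$ for $i\in I$ and $c_j=\Psi_{B_j}$ for $j\in J$, so that
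\begin{equation}\label{contact}
d\Psi=\sum_{i\in S}c_i\theta_i,\qquad\theta_i=dY_i-A_i\,dX_i=dB_i+X_i\,dA_i .
\end{equation}

\begin{lemma}\label{finite}
If $C$ is a connected component of the graph of a tame relation, then there is a relation of finite degree in the frame with digits $C$ and all $H_i=1$.
\end{lemma}

\begin{proof}
\emph{Step 1: chains of moves.}
Let $\cR$ be the ring generated by the polynomials in $\cB$ of degree $O(H)$ and the inverses of those not vanishing at $z$. In case (T2), adjoin also all $G(\mathbf P)$ and $G(\mathbf L)$, where $G\in\cB$ is a polynomial with $\deg_iG=O(\deg_i\Psi)$. The ring $\cR$ is closed under derivatives of finite order. Its members have degree $O(H)$ on $\Lambda_P$ and on $\Lambda_\ell$.

Let $\fm$ be the ideal of members vanishing at $z$. By Lemma \ref{kron} they vanish on both subspaces. In particular $\cR$, $\fm$ and the graph are the same for $P_0$ and $P_1$.

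Each curve $\tau_i(u)z$ lies in $\Lambda_P$ or $\Lambda_\ell$. So for $R\in\fm$, each Taylor coefficient of $R\circ\tau_i(u)$ of finite order in $u$ lies in $\fm$. By induction, $R$ vanishes as a formal power series on every \emph{chain} $\tau_{i_l}(u_l)\cdots\tau_{i_1}(u_1)z$.

Apply this to $\Psi$ and the chains $\tau_i(u)\tau_j(u')z$ and $\tau_j(u')\tau_i(u)z$, where $i\in I$ and $j\in J$. They differ only in $Y_i$ and $B_j$. Subtracting gives
$$U\,u\,\bigl(A_i(\tau_j(u')z)-a_i\bigr)+U'\,u'\,\bigl(X_j(\tau_i(u)z)-x_j\bigr)=0$$
with invertible power series $U,U'$. Thus either both brackets are zero, or $m_{ij}$ and $m'_{ij}$ are both non-zero.

\medskip\noindent\emph{Step 2: chains fill a hypersurface.}
Freeze the coordinates with index outside $C$ at their values at $z$. Let $\fH$ be the smooth formal hypersurface $\Psi=0$ at $z$ in the remaining $2|C|$ coordinates. We claim that a power series on $\fH$ that vanishes on all chains with indices in $C$ is zero.

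For indices in $C$, give weight $1$ to $X_i-x_i$ $(i\in I)$ and $A_j-a_j$ $(j\in J)$, and weight $2$ to
$$W_i=Y_i-a_iX_i-b_i,\qquad W_j=B_j+x_jA_j-y_j .$$
With any one of the $W$'s omitted, these are coordinates on $\fH$. For each edge $ij$ of a spanning tree of $C$, perform $\tau_i(-u)\tau_j(-u')\tau_i(u)\tau_j(u')$, with new parameters each time. This restores the coordinates of weight $1$, and to second order it only adds $uu'(m_{ij},m'_{ij})$ to $(W_i,W_j)$. Then perform one move for each element of $C$.

After one $W$ is omitted, the vectors attached to the edges of the tree form a basis. Hence the leading forms of our $2|C|-1$ coordinates along this chain are algebraically independent, and their degrees equal the weights. The part of lowest weight of a non-zero power series therefore survives on the chain, which proves the claim.

It follows that $\fm$ vanishes on $\fH$. Also, by the end of Step 1, the entries of $\mathbf P$ and $\mathbf L$ with index outside $C$ are invariant modulo $\fm$ under all moves with index in $C$. So they are constant on $\fH$.

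\medskip\noindent\emph{Step 3: the germs $\fZ$ and $\fL$.}
Let $\mathbf P^C$ consist of the entries of $\mathbf P$ with index in $C$. It embeds the slice of $\fH$ given by $A_j=a_j$ $(j\in C\cap J)$. The image $\fZ$ is a smooth formal germ of dimension $2|C|-1-|C\cap J|$. Since $\fm$ vanishes on $\fH$, the moves $\tau_j$ with $j\in C\cap J$ preserve $\fH$ and $\mathbf P^C|_\fH$. Hence the substitution $B_j=Y_j-A_jX_j$ identifies
\begin{equation}\label{product}
\fH\cong\fZ\times\{\text{formal neighborhood of }(a_j)_{j\in C\cap J}\}.
\end{equation}
We claim that every finite jet of $\fZ$ is definable from $P$ alone.

In case (T2), substitute $B_j=Y_j-A_jX_j$ in $\Psi$ for all $j\in J$, and let $G_\lambda$ be the coefficients of the result as a polynomial in the $A_j$. All $G_\lambda(\mathbf P)$ vanish at $z$. Step 1 applies to this whole list at once, because the first member of a list in $\cB$ that fails to vanish on $\Lambda_\ell$ (or $\Lambda_P$) is definable from $\ell$ (or $P$). So $\fZ$ lies in the $P$-definable scheme cut out by the $G_\lambda$, with the coordinates outside $C$ frozen. The conormal space of this scheme contains the value of
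$$\vartheta=\sum_{i\in C}c_i(dY_i-A_i\,dX_i)$$
at every point of $\Lambda_P$. It therefore contains $\vartheta(z)$ and the derivatives of $\vartheta|_{\Lambda_P}$ at $z$ in the variables $A_j$, $j\in C\cap J$. These $1+|C\cap J|$ covectors are independent: modulo the $\theta_i$ and the $dX_i$ with $i\in I$, the $j$-th derivative is $-c_j\,dX_j$. So the tangent space of the scheme has dimension at most $\dim\fZ$, and its germ equals $\fZ$.

In case (T1), $p$ is infinite. Choose entries $w$ of $\mathbf P^C$ that are coordinates on $\fZ$. Together with $\Psi$, the $A_j$ $(j\in C\cap J)$ and the frozen variables, they form local coordinates at $z$. The corresponding vector fields $\partial_w$ have coefficients in $\cR$, and they preserve $\fm$ by Step 2. For $j\in J$, the field $V_j=\partial_{A_j}-X_j\partial_{B_j}$, written in the original coordinates, also preserves $\fm$. Modulo $\fm$ it sends each of the new coordinates to $0$, to $1$ or, if $j\notin C$, to $-X_j$. All of these are killed by $\partial_w$ modulo $\fm$. So $V_j$ commutes with $\partial_w$ modulo $\fm$. As $V_j\mathbf P^C\equiv0$, the field $V_j$ sends every iterated $w$-derivative of $\mathbf P^C$ into $\fm$. On $\Lambda_P$, such a derivative is a rational function of degree less than $p$ with vanishing gradient, hence a constant. These constants are the Taylor data of $\fZ$, and the claim follows.

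Symmetrically, $\mathbf L^C$ gives a germ $\fL$ of dimension $2|C|-1-|C\cap I|$ and an analogue of \eqref{product}. The jets of $\fL$ are definable from $\ell$, by a description that is the same for $P_0$ and $P_1$.

\medskip\noindent\emph{Step 4: $\fH$ is algebraic.}
We transport orders of vanishing along chains, as in Nadel's argument for Fano varieties (\cite{Na}). By (D2) there is a sequence of incidences $\iota_0=(P,\ell),\iota_1,\iota_2,\dots$, all of the same type over $\cB$, in which consecutive terms share alternately the point and the line. We choose each new line or point to have dimension $\beta$ or $\alpha$, respectively, over $\cB$, $\iota_0$ and the shared element. Let $z_l$ and $\fH_l$ be the objects attached to $\iota_l$, and let $\K_0=\K_{\iota_0}$. Lemma \ref{kron} gives the following.
\begin{itemize}
\item[($*$)] A $\K_0$-linear combination of members of $\cR$ that vanishes at $z_{l+1}$ vanishes on the subspace $\Lambda$ shared by $z_l$ and $z_{l+1}$.
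\end{itemize}

Let $G$ be a polynomial of finite degree $N$ in the $2|C|$ coordinates. Through \eqref{product} it becomes a power series on $\fZ$, of some order $o$, whose coefficients are polynomials of degree at most $N$ in the $A_j$. Its order on $\fH$ lies between $o$ and $o+N$, and $o$ depends only on $\fZ$. The same holds for $\fL$. By Step 3, the orders of $G$ on $\fH_l$ and $\fH_{l+1}$ differ by at most $N$.

Fix $l$. Since $\dim\fH_0=2|C|-1$, for large $N$ there is a non-zero $G$ over $\K_0$ of order greater than $lN$ on $\fH_0$. It vanishes at $z_l$. So the locus over $\K_0$ of the $C$-coordinates of $z_l$ is a proper irreducible subvariety. By ($*$) these loci increase with $l$, so they stabilize. Hence a single non-zero $G$ vanishes at every $z_l$.

By ($*$), the functions vanishing at all $z_l$ with $l\ge1$ vanish on both subspaces through each of these points. So this class of functions is closed under taking Taylor coefficients of moves. As in Steps 1 and 2, $G$ vanishes on $\fH_1$, and hence on $\fH_0$. The space of polynomials of degree at most $\deg G$ vanishing on $\fH_0$ is determined by a finite jet of $\fZ$, and also by a finite jet of $\fL$. It is therefore definable from each of $\ell,P_0,P_1$, and its first non-zero member is the required relation.
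\end{proof}

\subsection{Periodicity}

The last step is a matroid analogue of the linear Kneser theorem of Hou, Leung and Xiang (\cite{HLX}).

Let $\Gamma$ be the ordered group obtained from ${}^*\mathbb Z$ by identifying $i$ and $i'$ when $p^i\asymp p^{i'}$, and put $\|i\|=\lg p^i$. Distinct digits of a frame are distinct in $\Gamma$. For a finite $T\subset\Gamma$ let
$$r_x(T),\qquad r_a(T),\qquad r_P(T)$$
be the transcendence degrees of $(x_i)_{i\in T}$ over $\K_\ell$, of $(a_i)_{i\in T}$ over $\K_P$, and of $(x_i,y_i)_{i\in T}$ over $\K_\cB$. These functions are submodular, and invariant under translation by integers in $\cB$. Put $\phi_1=r_x+r_a$ and $\phi_2=r_P+r_a$. Then
\begin{equation}\label{window}
\phi_1(T)\ge|T|\qquad\text{if }\|\max T-\min T\|<\alpha+\beta .
\end{equation}
Indeed, $T$ splits into two parts of diameters less than $\alpha$ and $\beta$, and the proof of Lemma \ref{kron} applies to each part.

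Take an admissible triple and $\omega$ as in Lemma \ref{tame}. Apply Lemmas \ref{tame}, \ref{finite} and \ref{smooth}, and repeat the last two while the graph is disconnected. We obtain a smooth relation of finite degree with a connected graph, on a set of digits $C$. For $h=1,2$ we claim that
\begin{equation}\label{circuit}
\phi_h(C)\le h(|C|-1)+1,\qquad\phi_h(T)\ge h|T|+1\quad(\emptyset\ne T\subsetneq C).
\end{equation}

By Lemma \ref{kron}, the locus of $(x_i)_{i\in C}$ over $\K_\ell$ is parametrized by $\Lambda_\ell$ through \eqref{missing}. So $r_x(C)=|I|$, and likewise $r_a(C)=|J|$. The scheme in Step 3, case (T2), now has finite degree and is defined over $\K_\cB$. So $r_P(C)\le2|C|-1-|J|$. This gives the first inequality.

For the second, let $\rho_x$ be the rank of $(dX_i)_{i\in T}$ on $\Lambda_\ell$ at $z$, and $\rho_a$ that of $(dA_i)_{i\in T}$ on $\Lambda_P$. Then $r_x(T)\ge\rho_x\ge|T\cap I|$ and $r_a(T)\ge\rho_a\ge|T\cap J|$. Some edge $ij$ leaves $T$, and $m_{ij},m'_{ij}\ne0$, so $\rho_x+\rho_a\ge|T|+1$. By \eqref{contact}, the forms $\theta_i$ $(i\in T)$ are independent on $\fH$, and they vanish on $\Lambda_\ell$. So $(dX_i,dY_i)_{i\in T}$ has rank at least $|T|+\rho_x$ on $\fH$ at $z$. By Step 2, $\fH$ maps into the locus of $(x_i,y_i)_{i\in T}$ over $\K_\cB$, which is smooth at that point. Hence $r_P(T)\ge|T|+\rho_x$, and \eqref{circuit} follows.

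Translate $C$ so that $\min C=0$, and put $\Delta=\max C$. A singleton has $\phi_1=2$, so $\Delta>0$. By construction,
\begin{equation}\label{diam}
p^\Delta\ll\omega D,\qquad \eta_0:=\alpha+\beta-\|\Delta\|>0 .
\end{equation}
\emph{The set $C\subset\Gamma$ depends only on $(P,\ell)$.} Indeed, if $C'$ arises from other choices, then submodularity and \eqref{window} give $\phi_1(C\cap C')\le|C\cap C'|$. As $0\in C\cap C'$, \eqref{circuit} forces $C=C'$.

Let $\Gamma_C$ be the group generated by $C$. Call a finite $U\subset\Gamma_C$ \emph{connected} if the intersection graph of the translates $C+u$, $u\in U$, is connected.

\begin{lemma}\label{ears}
A connected set $U$ can be ordered so that each translate after the first meets the union of the earlier ones in a proper non-empty subset of itself. Consequently
\begin{equation}\label{ear}
\phi_h(C+U)\le h\bigl(|C+U|-|U|\bigr)+1\qquad(h=1,2).
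\end{equation}
\end{lemma}

\begin{proof}
If $|U|\ge2$, take an end block $U'$ of the intersection graph. It contains at most one cut vertex, so one of $\max U'$, $\min U'$, say $u$, is not a cut vertex. The largest, respectively smallest, element of $C+u$ lies in no other translate. Put $u$ last and use induction. By submodularity and \eqref{circuit}, a translate that brings $l$ new elements increases $\phi_h$ by at most $h(l-1)$.
\end{proof}

If $\gamma>0$ and $\|\gamma\|<\eta_0$, then $C$ and $C+\gamma$ are disjoint, since otherwise \eqref{ear} for $U=\{0,\gamma\}$ contradicts \eqref{window}. So all gaps in $C$ have length at least $\eta_0$.

Every finite subset of $\Gamma_C$ lies in $C+U$ for some connected $U$. Enlarge $U$ repeatedly as follows: for $\gamma\in C+U$, add $\gamma-\Delta$ if $\gamma\ge\Delta$, and add $\gamma$ if $\gamma<0$. Each new element of $C+U$ lies in $[0,\Delta)$ or is closer to this interval than $\gamma$ by at least $\eta_0$. So the process stops. The resulting $U$ is connected. Distinct $\gamma\notin[0,\Delta)$ give distinct members of $U$, so
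\begin{equation}\label{closed}
\phi_h(C+U)\le h\bigl(|C+U|-|U|\bigr)+1\le h\,\bigl|(C+U)\cap[0,\Delta)\bigr|+1 .
\end{equation}

By \eqref{window} and \eqref{closed}, $C+U$ cannot contain both $\Delta$ and $\Delta+\gamma$ with $\gamma>0$ and $\|\gamma\|<\eta_0$. Thus $\Gamma_C$ contains no such $\gamma$, and so it is cyclic. Let $\gamma_0\in\cB$ represent its positive generator, and put
$$s=p^{\gamma_0},\qquad e=\tr_s(P_0/\ell),\qquad f=\tr_s(\ell/P_0).$$
Both $e$ and $f$ are positive, because $\alpha,\beta>0$.

\medskip\noindent\emph{Proof of} (a).
From \eqref{window} and \eqref{closed} we get
$$e+f=\Delta/\gamma_0+1,\qquad\tr_s(P_0/\cB)+f\le2\Delta/\gamma_0+1 .$$
This is (a). Since $x,a\in\F_{q^2}$, the function $\phi_1$ is at most $e+f$ on finite subsets of $\Gamma_C+2n\mathbb Z$. By \eqref{window}, this group has no more elements in $[0,\Delta]$ than $\Gamma_C$ has. Hence $2n\in\Gamma_C$, that is, $s^m\asymp q^2$ for some finite $m$.

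\medskip\noindent\emph{Proof of} (b).
Use the triple $(\emptyset,Z,t)$. As $C$ does not depend on $\omega$, \eqref{diam} holds for every infinite $\omega\in\cB$ with $\lg\omega=0$. If $s^{e+f-1}/D$ were infinite, the integer part of its logarithm would be such an $\omega$ violating \eqref{diam}. So $s^{e+f-1}\ll D\ll|Z|/t$.

\medskip\noindent\emph{Proof of} (c).
Let $P=P_0$ and $w=\delta(P/\cB)$. Choose $Z'\subset Z$ in $\cB$, containing $P$, with $\lg|Z'|$ close to $w$. Then $\lg|\ell\cap Z'|\ge\alpha$.

By Lemma \ref{disjoint}, the lines containing at least $2|Z'|^{1/2}$ points of $Z'$ have at most $2|Z'|$ incidences with $Z'$. Since $\delta(P,\ell/\cB)=w+\beta>w$, the line $\ell$ is not among them. Thus $w\ge2\alpha$.

Suppose that $w<\alpha+\|\Delta\|$, so that $w<2\alpha+\beta$. Take a definable $t'$ with $\lg t'$ slightly less than $\alpha$. Then $\lg D$ and $\lg M$ are close to $w-\alpha$ and $w-2\alpha$, while $\delta(\ell/\cB)=w+\beta-\alpha$. So $(\cB,Z',t')$ is admissible for the pair of points $(P_0,P_0)$. It yields the same set $C$, and \eqref{diam} gives $\|\Delta\|\le\lg D$. This is false when $\lg D$ is close enough to $w-\alpha$.

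\medskip\noindent\emph{Proof of} (d).
For $T\subset\Gamma_C$ let $F_T$ be the perfect closure of $\K_\ell(x_i:i\in T)$. We first show that $F_C/F_T$ is a regular extension for every $T\subset C$. By Frobenius invariance we may check this before translating $C$.

The conormal space $\mathcal N$ of $\fL$ is defined over $\K_\ell$, has dimension $|I|+1$, and contains $\vartheta=\sum_ic_i(z)(dB_i+x_i\,dA_i)$. The point $[\vartheta]$ of the projective space $\mathbb P(\mathcal N)$ determines all $x_i$ rationally. As $r_x(C)=|I|$, it is a generic point. Fixing $(x_i)_{i\in T}$ imposes linear conditions on it. So $\K_\ell([\vartheta])$ is purely transcendental over $\K_\ell(x_i:i\in T)$, and regularity follows. The same holds for all translates of $C$.

Now take $U$ as in \eqref{closed}, with $C+U$ containing $\Gamma_C\cap[0,\Delta]$ and any prescribed finite subset of $\Gamma_C$. By \eqref{window}, equality holds in \eqref{closed} for $h=1$, for both $P_0$ and $P_1$. So each use of submodularity in Lemma \ref{ears} is an equality. This means the following. When a translate $C'$ is added to the union $C''$ of the earlier ones, $F_{C'}$ and $F_{C''}$ are algebraically independent over $F_{C'\cap C''}$. By regularity they are linearly disjoint over it.

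Hence the locus of $(x_i)_{i\in C+U}$ over $\K_\ell$ is determined, step by step, by that of $(x_i)_{i\in C}$. The latter is parametrized by $\Lambda_\ell$ and is the same for $P_0$ and $P_1$. Since $y=ax+b$, this proves (d) and completes the proof of Proposition \ref{str}. \qed

\section{Proof of Theorem \ref{sharp}}

For $1\le L\le q$ there is $A\subset\F_q$ with $L/2\le|A|\le L$ and $|A-A|\le2|A|$. Indeed, take an $\F_p$-subspace $V$ with $|V|\le L<p|V|$, and let $A$ be the union of an arithmetic progression of $\lfloor L/|V|\rfloor$ cosets of $V$.

Let $L=\eta q^{1-\frac1k}$ and $E_0=A\times\F_q$. The class of a tuple is determined by the differences $v_i-v_0$, so there are at most $|E_0-E_0|^k\le(2\eta)^kq^{2k-1}$ classes. This proves i).

For ii), write $\F_q^d$ as the orthogonal sum of a non-degenerate plane and $\frac d2-1$ hyperbolic planes. Let $U$ be a totally isotropic subspace of dimension $\frac d2-1$ in the sum of the latter. Take $E=E_0+U$, where $E_0$ is the planar set above for $k=2$. Then $E$ has the same Gram matrices as $E_0$, and only $O(q^2)$ classes have singular Gram matrix. \qed

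\section{Proof of Corollary \ref{ratio}}

Let $R$ be the set of ratios. Take $Q=x_1x_2$ and $E=A\times\F_q$. Consider a triangle in $E$ with edge vectors $(u_1,u_2)$ and $(w_1,w_2)$ at its first vertex. If $u_1\ne0$, a rotation takes them to $(1,u_1u_2)$ and $(w_1/u_1,u_1w_2)$, and $w_1/u_1\in R$. The triangles with $u_1=0$ form at most $2q^2$ classes. So $|T^2_{2,Q}(E)|\le q^2(|R|+2)$, and Theorem \ref{plane} gives $|R|\gg_\epsilon q$. \qed

\section{Appendix}

\subsection{Coarse dimension}

We recall the proofs of (D1)--(D3), for elements of finite dimension. Below, $\rho$ is rational.

Suppose that $c\in Y$ and $c'\in Y'(c)$, where $Y$ and the function $Y'$ are $\cA$-definable and $|Y'(c)|\le q^\rho$. These conditions define a set of at most $|Y|q^\rho$ pairs containing $(c,c')$. This gives one inequality in (D1). Conversely, let $Y\in\dcl(\cA)$ contain $(c,c')$, and let $\rho<\delta(c'/\cA,c)$. The fiber of $Y$ over $c$ has at least $q^\rho$ elements, and at most $|Y|q^{-\rho}$ points have so large a fiber. This gives the other inequality.

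For (D2), each $\cA$-definable set containing $c$ has $\lg$ of its size at least $\delta(c/\cA)$. It is therefore not covered by finitely many $\cA'$-definable sets for which this quantity is smaller than $\delta(c/\cA)$. There are countably many sets of each kind. By saturation, some $c'$ lies in all sets of the first kind and in none of the second. The same argument, applied to the single set $Y$, gives (D3).

\end{document}
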